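# Universal surface exponents at the first-order transition of the two-dimensional Potts model

Claude

*Autonomous unpublished manuscript*

**Abstract.** At a first-order bulk transition the order parameter of a free surface can vanish continuously. For the square-lattice Potts model with $q>4$ states, numerical studies disagree on whether the corresponding exponents depend on $q$. We prove that for every integer $q\ge5$ the surface magnetization is of order $T_c-T$ and the surface excess magnetization is of order $(T_c-T)^{-1/3}$. The interface bounding the disordered layer has exponents $\nu_\parallel=2/3$ and $\nu_\perp=1/3$, and the surface scaling dimension is $x_1=3$. These power laws hold up to constant factors. The proof starts from an exact sum rule for the surface magnetization.

## I. Introduction

Near a continuous phase transition, a free surface has critical exponents of its own [1]. A surface can also be critical when the bulk transition is discontinuous. As the transition is approached from below, a layer of the disordered phase grows at the surface, and the surface order parameter goes continuously to zero. This surface induced disordering was first analyzed in Landau theory and in effective interface models [2,3].

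For microscopic models the exponents have remained in dispute. Iglói and Carlon [4] solved the two-dimensional Potts model in the limit $q\to\infty$. They argued from DMRG data that its exponents hold for all $q>4$. Li and Pleimling [5] later simulated large systems with $q=5$, 9, 16 and 100, and concluded that the exponents vary with $q$.

Rigorous work has since clarified the transition point itself. Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion [6] proved that the transition is discontinuous for all $q>4$. Dober, Glazman and Ott showed that at $T_c$ the order–disorder interface converges to a Brownian bridge [7], and that a disordered layer wets the order–order interface [8]. Away from coexistence, a layer with exponent $1/3$ has been established for the Ising model in a weak field [9]. We know of no derivation of the Potts surface exponents at any finite $q>4$.

In this paper we derive them for every integer $q\ge5$. The result confirms the prediction of Ref. [4] and shows that the values in Ref. [5] are not asymptotic.

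Section II defines the model and the observables. Section III collects known results and derives the sum rule. Section IV states and proves the theorem, and Section V discusses it.

## II. Model and quantities

We consider spins $s_{x,y}\in\{1,\dots,q\}$ on the strip $x\in\mathbb Z$, $0\le y\le M$, with
$$\mathcal H=-\sum_{\langle i,j\rangle}\delta(s_i,s_j).$$
The row $y=0$ is a free surface. The row $y=M$, called the top, is fixed in state 1. The semi-infinite system is the limit $M\to\infty$. With $T_c=1/\ln(1+\sqrt q)$, we put
$$t=\frac{T_c-T}{T_c},\qquad e^{1/T}-1=\sqrt q\,e^{\varepsilon}.$$
Positive constants $c,C$ depend only on $q$, and $a\asymp b$ means $cb\le a\le Cb$. For small $t$ we have $\varepsilon\asymp t$. Distances are measured in the maximum norm.

Let $\sigma_{x,y}=(q\,\delta(s_{x,y},1)-1)/(q-1)$. The magnetization profile is $m(y)=\langle\sigma_{0,y}\rangle$, the surface magnetization is $m_1=m(0)$, and $m_b$ is the magnetization of the ordered bulk. We write $m_c(M)$ for the surface magnetization of the strip at $T_c$. The excess magnetization and the surface correlator are
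$$m_s=\sum_{y\ge0}\big(m_b-m(y)\big),\qquad C_{ss}(x)=\frac{q\langle\delta(s_{0,0},s_{x,0})\rangle-1}{q-1}-m_1^2 .$$
Three exponents are defined by $m_1\sim t^{\beta_1}$, $m_s\sim t^{\beta_s}$ and $m_c(M)\sim M^{-x_1}$.

We use the random-cluster representation, coupled to the spins in the usual way [10]. A bond $e$ is open ($\omega_e=1$) or closed ($\omega_e=0$). An open bond has weight $\sqrt q\,e^{\varepsilon_e}$, a cluster has weight $q$, and the top is wired. Then $m(y)$ is the probability that $(0,y)$ is connected to the top. We call this event $\mathcal C$ when $y=0$. In the proofs, $\varepsilon_e\ge0$ may depend on the height of the midpoint of $e$.

Two neighboring faces are joined by a dual bond if the bond between them is closed. Let $\mathcal W$ be the dual cluster of the exterior $y<0$. The *interface* $\gamma$ is the curve separating $\mathcal W$ from the cluster of the top, oriented from left to right.

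The interface consists of diagonal segments joining bond midpoints. It has an open path on its left and a dual path on its right. It turns left at closed bonds and right at open ones, where the missing bonds below the surface count as closed and the bonds in the top row as open. With its corners rounded, it is a simple curve.

We use four measures of its height at column $n$:

- $h_n$ is the largest $y$ for which the face $(n+\frac12,y-\frac12)$ belongs to $\mathcal W$.
- $l_n$ is the smallest $y$ for which $(n,y)$ is connected to the top.
- $u_n$ and $w_n$ are the heights of the first and last visits of $\gamma$ to the line $x=n$.

The first two locate the highest and lowest crossings of the line $x=n+\frac14$. Columns whose vertical bonds are all open have positive density, and $\gamma$ crosses each of them only once. Hence $u_n$ depends only on the bonds to the left of column $n$, and $w_n$ only on those to its right.

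The two lengths of the layer are read off from
$$G(n)=\langle(h_n-h_0)^2\rangle .$$
This function saturates at a value of order $\xi_\perp^2\sim t^{-2\nu_\perp}$ once $n$ exceeds $\xi_\parallel\sim t^{-\nu_\parallel}$.

## III. Exact relations in presence of surface induced disordering

### A. Known results

We freely use duality, the domain Markov property, the FKG inequality, and monotonicity in couplings and boundary conditions [10]. Monotonicity also gives the existence of the limit $M\to\infty$. Changing the boundary condition on $k$ sites changes probabilities by at most a factor $q^k$. Two deeper results are needed, both for $q>4$ and $\varepsilon=0$.

**(A)** [6] In the free infinite-volume state, a site is connected to distance $r$ with probability at most $e^{-\alpha r}$, where $\alpha>0$. The wired state percolates.

In particular $m_b(T_c)>0$. The two states are distinct and dual to each other, so the density $p_w$ of open bonds in the wired state exceeds $1/2$.

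**(B)** [7] Wire the boundary of the upper half of $[-n,n]^2$ and leave that of the lower half free. In each column, record the lowest site connected to the wired boundary and the highest face dual-connected to the free boundary. After diffusive rescaling, these two envelopes converge jointly in law to the same nondegenerate Brownian bridge.

Result (A) has the following consequence. In a wired domain with all $\varepsilon_e\ge0$, for any $k$ given faces,
$$P(\text{they lie in distinct dual clusters, each reaching distance }r)\le e^{-\alpha rk}. \tag{1}$$
Indeed, the dual measure is dominated by the free state at $\varepsilon=0$, and revealing one dual cluster leaves a wired domain. In the same way, conditioning on $\mathcal W$ leaves a wired domain.

### B. A transfer matrix bound

Let $X_n$ consist of the spins and vertical bonds of column $n$. This is a stationary Markov chain with finitely many states, and it is reversible by reflection symmetry. Its transition operator $\mathsf T$ is positive semidefinite, because the Boltzmann factor of each horizontal bond is a positive semidefinite kernel. Norms below refer to $L^2$ of the stationary law.

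For an event $E$ depending on the bonds in a block of columns $[a,b]$, set
$$\mathsf T_E(X,X')=P(E,\ X_b=X'\mid X_a=X).$$
If $A$ depends on bonds to the left of the block and $B$ on bonds to its right, then
$$P(A\cap E\cap B)\le\|\mathsf T_E\|\sqrt{P(A)P(B)} . \tag{2}$$
This holds because the left side is the matrix element of $\mathsf T_E$ between $P(A|X_a)$ and $P(B|X_b)$.

The adjoint of $\mathsf T_E$ is the operator of the mirror image of $E$. Since $\mathsf T_E\mathsf T_E^*$ is a finite matrix with nonnegative entries,
$$\|\mathsf T_E\|\le\limsup_{k\to\infty}P(E^{(2k)})^{1/2k}, \tag{3}$$
where $E^{(2k)}$ requires $E$ and its mirror image to alternate in $2k$ consecutive blocks. This is a one-dimensional chessboard estimate [11].

### C. The sum rule

Let $W$ be the direction angle of $\gamma$, followed continuously along the curve. We normalize it to pass from $-\pi/4$ to $\pi/4$ where $\gamma$ goes beneath a surface site. Since $\gamma$ is a simple curve in a strip, the theorem of turning tangents gives the following facts.

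- The normalization is the same at all contacts with the surface.
- At a contact with the top, $W$ passes from $\pi/4$ to $-\pi/4$.
- At the highest crossing of $x=\frac14$, $W=\pi/4$.
- At any point, $W$ differs by at most $\pi$ from the angle that the earlier part of $\gamma$ sweeps around that point. In particular, $W$ is bounded for fixed $M$.

Define $z>1$ by $z+z^{-1}=\sqrt q$, and give each segment of $\gamma$ the weight $z^{2W/\pi-1/2}$. Let $I(e)$ and $O(e)$ be the expected total weights of the segments entering and leaving the midpoint of $e$. This is the parafermionic observable of Beffara, Duminil-Copin and Smirnov [12]. The local relation (5) below is theirs, and we rederive it in our notation.

**Lemma 1.** *Put $\kappa(\varepsilon)=z(e^\varepsilon-1)/(1+ze^\varepsilon)$. Then*
$$m_1-P(h_0=M)=\sum_e\kappa(\varepsilon_e)\,I(e), \tag{4}$$
*where the sum runs over the bonds below the top row whose midpoint has $x\in\{0,\frac12\}$.*

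*Proof.* Write $\rho=e^{\varepsilon_e}$. Pair the configurations in which $\gamma$ visits $e$ by switching the state of $e$. In one member of a pair, $\gamma$ visits $e$ once. In the other, it also runs around a finite loop and visits $e$ twice. The loop is counterclockwise if the single visit occurs with $e$ closed, and clockwise otherwise. In units of the weight of the first entering segment, we find:

| Single visit with | Probability ratio, closed : open | Closed: in; out | Open: in; out |
|---|---|---|---|
| $e$ closed | $\sqrt q:\rho$ | $1;\ z$ | $1+z^2;\ z^{-1}+z$ |
| $e$ open | $1:\rho\sqrt q$ | $1+z^{-2};\ z+z^{-1}$ | $1;\ z^{-1}$ |

Both rows give the same ratio of outgoing to incoming weight, namely $(z+\rho)/(1+z\rho)$. Therefore
$$I(e)-O(e)=(1-z^{-1})\,\kappa(\varepsilon_e)\,I(e). \tag{5}$$
Beneath a surface site, $I-O=-(1-z^{-1})m_1$. At a bond of the top row, $I-O=(1-z^{-1})P(h_0=M)$. Every segment leaves one midpoint and enters another, so by translation invariance $I-O$ sums to zero over one period. ∎

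The highest crossing of $x=\frac14$ has weight 1 and enters the horizontal bond at height $h_0$. All weights are positive and $\kappa<1$. Hence, if $\varepsilon_e=\varepsilon$ at all heights $\ge y$,
$$m_1\ge\kappa(\varepsilon)\,P(h_0\ge y). \tag{6}$$

## IV. Results

**Theorem.** *For every integer $q\ge5$ there are $t_0>0$ and $n_0$ such that, in the semi-infinite system with $0<t<t_0$:*

*(a) $m_1\asymp t$, with the explicit lower bound $m_1\ge\kappa(\varepsilon)$.*

*(b) $m_s\asymp t^{-1/3}$. More precisely, $0\le m_b-m(y)\le C/(ty^3)$ for $y\ge1$, and $m_b-m(y)\ge c$ for $y\le ct^{-1/3}$.*

*(c) $G(n)\asymp\min(n,t^{-2/3})$ for $n\ge n_0$.*

*(d) $C_{ss}(x)\ge ct^2$ for $0\le x\le ct^{-2/3}$, and the exponential decay length of $C_{ss}$ is at least $ct^{-2/3}/\ln(1/t)$.*

*Furthermore, at $T_c$:*

*(e) $m_c(M)\asymp M^{-3}$.*

Table I compares the resulting exponents with the numerical estimates.

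**Table I.** Monte Carlo estimates of Ref. [5] and exact values. Ref. [5] obtains the two lengths from spin correlators, while the last row obtains them from $G$.

| $q$ | $\beta_1$ | $\beta_s$ | $\nu_\parallel$ | $\nu_\perp$ |
|---|---|---|---|---|
| 5 | 0.64(2) | −0.63(3) | 0.42(3) | 0.56(5) |
| 9 | 0.79(1) | −0.54(2) | 0.53(4) | 0.46(2) |
| 16 | 0.90(2) | −0.46(3) | 0.55(3) | 0.43(2) |
| 100 | 0.95(2) | −0.40(2) | 0.59(2) | 0.38(2) |
| all $q\ge5$, exact | $1$ | $-1/3$ | $2/3$ | $1/3$ |

Lemmas 2–5 hold uniformly in $M$ and in $\varepsilon\ge0$. Result (B) is used only in Sec. IV D.

### A. Overhangs and spirals

Let $\Gamma_\ell$ be the part of $\gamma$ between its first visit to $x=-\ell$ and its last visit to $x=\ell$. Let $D_\ell$ be its diameter.

**Lemma 2.** *There is $K$ such that $P(D_\ell\ge K\ell)\le Ce^{-c\ell}$ for all $\ell$. As $D_\ell$ increases with $\ell$, both $D_1$ and $D_2$ have exponential tails.*

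*Proof.* Take an integer $K>4$ and large $\ell$. For fixed $M$, the fully open columns ensure that $D_\ell/\ell\to2$ almost surely. By summing over the scales $2^j\ell$, it therefore suffices to bound the probability of
$$\{D_\ell\ge K\ell,\ D_{2\ell}<2K\ell\}.$$
On this event $\Gamma_{2\ell}$ stays within vertical distance $2K\ell$ of $u_{-2\ell}$. There are two cases.

*(i) $\Gamma_\ell$ stays in $|x|<2\ell$.* Its vertical extent is then at least $K\ell$. So for some integer $s$ the following event $E$ occurs: the rectangle $[-2\ell,2\ell]\times[s,s+H]$, with $H=K\ell-4$, is crossed vertically by both an open path and a dual path.

On $E^{(2k)}$, consider the union of the $2k$ rectangles. The dual crossings of the odd blocks lie in distinct dual clusters of this union, because the open crossings of the even blocks separate them. Wiring its boundary and using (1) gives
$$P(E^{(2k)})\le q^{16\ell k+2H}\big(4\ell\,e^{-\alpha(H-1)}\big)^k .$$
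For large $K$, Eq. (3) yields $\|\mathsf T_E\|\le Ce^{-\ell}$.

*(ii) $\Gamma_\ell$ reaches $|x|=2\ell$.* Then $\gamma$ crosses $[\ell,2\ell]$ or $[-2\ell,-\ell]$ from right to left. Let $[a,b]$ be that interval shortened by one at each end. Take a minimal arc of $\gamma$ from $x=b+\frac12$ to $x=a-\frac12$.

The two sides of this arc show that, for some $y_1,y_2$, the following event $E$ occurs. An open path in the block joins $(a,y_1)$ to $(b,y_2)$. A dual path crosses the block above it, entering and leaving through the vertical bonds just above these two sites.

On $E^{(2k)}$ these paths join into an open crossing of length $L=2k(b-a)$ with a dual crossing above it. Wire the two ends of this region and condition on the lowest open crossing. The domain above it is wired, so (1) gives
$$P(E^{(2k)})\le q^{2M+2}Me^{-\alpha(L-1)}.$$
Hence $\|\mathsf T_E\|\le e^{-\alpha(\ell-2)}$.

Given $u_{-2\ell}=y$, at most $C\ell^2$ events $E$ are needed to cover both cases. By (2), the probability in question is at most
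$$C\ell^2e^{-c\ell}\sum_{|y-y'|\le2K\ell}\sqrt{P(u_{-2\ell}=y)\,P(w_{2\ell}=y')}\le C\ell^3e^{-c\ell}.\qquad∎$$

**Lemma 3.** *For the bonds in (4), $\sum_eI(e)\le C$.*

*Proof.* At most $C(D_1+1)$ segments of $\gamma$ enter these bonds. Let $W^*$ be the largest $|W|$ among them. By Lemma 2 and the Cauchy–Schwarz inequality, it suffices to show that all exponential moments of $W^*$ are bounded.

Suppose that $|W|\ge2\pi(k+2)$ on one such segment, with $k$ large. Then $\gamma$ contains $k$ disjoint arcs in the half-plane to the right of the segment's midpoint, each joining the vertical ray above that point to the ray below it. These arcs are nested and belong to $\Gamma_1$. Counted from the inside, the $j$th reaches at least $j/2$ to the right.

Suppose also that $D_1<r$. The parts of the arcs in $x>1$ then lie in a rectangle $R$ of side at most $Cr$. We choose $R$ with its left side on $x=1$ and its position determined by $u_{-1}$.

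The dual paths along arcs $j$ and $j+2$ are separated by arc $j+1$. So $R$ contains $\lfloor k/5\rfloor$ faces in distinct dual clusters of $R$, each reaching distance $k/5$. We condition on $u_{-1}$, wire the boundary of $R$ and apply (1):
$$P\big(W^*\ge2\pi(k+2)\big)\le Ce^{-cr}+q^{Cr}\big(Cr^2e^{-\alpha k/5}\big)^{\lfloor k/5\rfloor}.$$
With $r=k^{3/2}$ this is at most $Ce^{-ck^{3/2}}$. ∎

The probability $P(h_0=M)$ decreases with $\varepsilon$, and by (4) it equals $m_c(M)$ at $\varepsilon=0$. Since $\kappa(\varepsilon)\le\varepsilon$, Eqs. (4) and (6) give, in every uniform strip,
$$\kappa(\varepsilon)\le m_1\le m_c(M)+C\varepsilon. \tag{7}$$

### B. The interface is at most diffusive

**Lemma 4.** *There is a function $g$ with $|\sqrt{G(n)}-\sqrt{g(n)}|\le C$ such that $g(n)$ is nondecreasing and $g(n)/n$ is nonincreasing. Moreover, for $n\ge1$,*
$$G(n)\le Cn,\qquad\Big\langle\max_{0\le k\le n}(l_k-u_0)^2\Big\rangle\le Cn. \tag{8}$$

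*Proof.* Let $f(X_0)$ be the conditional mean of $u_0$ given $X_0$. Given $X_0$, the variables $u_0$ and $w_0$ are independent, and by reflection they have the same law. Thus
$$2\langle(u_0-f(X_0))^2\rangle=\langle(u_0-w_0)^2\rangle\le C$$
by Lemma 2. The same lemma then bounds $h_0-f(X_0)$, $l_0-f(X_0)$ and $f(X_1)-f(X_0)$ in $L^2$.

Put $g(n)=\langle(f(X_n)-f(X_0))^2\rangle$. By the spectral theorem, $g(n)$ is a positive combination of the functions $1-\lambda^n$ with $\lambda\in[0,1]$. This gives both monotonicity properties, and $g(n)\le ng(1)\le Cn$.

For the maximum we use the forward–backward martingale decomposition [13]:
$$f(X_{k+1})-f(X_{k-1})=\big[f(X_{k+1})-\mathsf Tf(X_k)\big]-\big[f(X_{k-1})-\mathsf Tf(X_k)\big].$$
The brackets are forward and backward martingale differences, each of variance at most $g(1)$. Summing over odd $k$ and using Doob's inequality gives the bound for $f$ at even columns. The remaining errors are $O(n)$ variables bounded in $L^2$, so their maximum has mean square at most $Cn$. ∎

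We also need this bound on the rare event $\mathcal C$.

**Lemma 5.** *Let $4b\le M$, and let $m_1^{(b)}$ be the surface magnetization of the strip of width $b$ at the same temperature. For $n\ge1$,*
$$P(\mathcal C,\ h_n\ge4b)\le C\,m_1^{(b)}\,n/b^2+Ce^{-cb}.$$

*Proof.* Let $h_k'\ge h_k$ be the height obtained after closing all bonds at heights below $b$. If $h'_k=y\ge2b$ and $h_k\ne y$, then the face $(k+\frac12,y-\frac12)$ lies outside $\mathcal W$ and is dual-connected to distance $y-b$. Conditioning on $\mathcal W$ and summing (1) over $y$ gives
$$P(h'_k\ge2b,\ h'_k\ne h_k)\le Ce^{-cb}.$$
By Lemma 2, also $P(\mathcal C,\ h_0\ge2b)\le Ce^{-cb}$.

Up to these errors, the event in the lemma implies $\mathcal U=\{h_0'<2b,\ h_n'\ge4b\}$, and $\mathcal U$ implies $h_n-h_0\ge2b$. Hence $P(\mathcal U)\le Cn/b^2+Ce^{-cb}$ by (8). Finally, $\mathcal U$ depends only on bonds at heights $\ge b$, so monotonicity gives $P(\mathcal C\,|\,\mathcal U)\le m_1^{(b)}$. ∎

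### C. Upper bounds

*The strip at $T_c$.* Raise $\varepsilon_e$ from 0 to $\varepsilon$ on a finite set $Q$ of bonds. By monotonicity and (7), $P(\mathcal C)$ grows by at most $C\varepsilon$. Differentiating at $\varepsilon=0$ gives
$$m_c(M)\sum_{e\in Q}\big[\langle\omega_e\,|\,\mathcal C\rangle-\langle\omega_e\rangle\big]\le C. \tag{9}$$

Let $a_y$ be the probability that a bond at height $y$ is open. The strip is self-dual, so $a_y+a_{M-1/2-y}=1$. Lowering both boundaries by one row increases the measure, so $a_{y+1}\ge a_y$. Consequently
$$a_y+a_{y+1/2}\le1\qquad\text{for integers }y\le(M-1)/2. \tag{10}$$

Take $M$ large and $b=\lfloor M/16\rfloor$, so that $M\le17b$. Suppose that
$$m_c(M)\ge M^{-3}\quad\text{and}\quad m_c(M)\ge17^{-3}m_c(b). \tag{11}$$
Choose $\eta>0$ with $2(1-\eta)p_w>1$. By Lemma 5 there is $\delta>0$ such that $P(h_n\ge4b\,|\,\mathcal C)\le\eta$ for $1\le n\le\delta M^2$.

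Let $Q$ consist of the lower and left sides of the faces $(n+\frac12,y+\frac12)$ with $1\le n\le\delta M^2$ and $4b\le y\le(M-1)/2$. Both $\mathcal C$ and $h_n$ are determined by $\mathcal W$. If $h_n<4b$, such a face lies outside $\mathcal W$, and each of its sides is open with conditional probability at least $p_w$.

By (10), each face therefore contributes at least $2(1-\eta)p_w-1$ to the sum in (9). There are at least $cM^3$ faces, so $m_c(M)\le CM^{-3}$.

Whether or not (11) holds, we have shown that
$$M^3m_c(M)\le\max\big(C,\ b^3m_c(b)\big).$$
Induction gives $m_c(M)\le CM^{-3}$ for all $M$. Letting $M\to\infty$ in (7) now proves (a).

*The layer below $T_c$.* In a strip of width $M\ge y\ge1$, lower $\varepsilon_e$ to zero at all heights below $y$. This can only increase $P(h_0\ge y)$. The modified system has surface magnetization at most $m_c(y)$, as one sees by wiring row $y$. Applying (6) to it, we obtain for the uniform system
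$$P(h_0\ge y)\le\frac{m_c(y)}{\kappa(\varepsilon)}\le\frac{C}{t\,y^3}. \tag{12}$$

If $h_0\le y$, the site $(0,y)$ lies in the wired domain above $\gamma$. It is then connected to the top with conditional probability at least $m_b$. Hence $m_b-m(y)\le P(h_0>y)$. In the semi-infinite system we also have $m(y)\le m_b$ by monotonicity. This gives the upper bounds in (b), since
$$m_s\le\sum_{y\ge1}\min\big(1,C/(ty^3)\big)\le Ct^{-1/3}.$$
Equation (12) also yields $\langle h_0^2\rangle\le Ct^{-2/3}$. Together with (8), this is the upper bound in (c).

### D. Lower bounds

**Lemma 6.** *For every $A\ge1$ there is $c_A>0$ such that the following holds for large $N$ and $0\le\varepsilon\le N^{-3/2}$. Let $H=\lceil(A+2)\sqrt N\rceil$, and let $[-N,N]\times[0,H]$ be free at the bottom and wired on its other three sides. With probability at least $c_A$, no site with $|x|\le N/2$ and $y\le A\sqrt N$ is connected to the wired boundary.*

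*Proof.* The rectangle has $O(N^{3/2})$ bonds. Setting $\varepsilon=0$ therefore changes probabilities only by a bounded factor.

Let $P'$ be the measure in (B) with $n=N$, and let $\mathcal W$ be the dual cluster of its free boundary. We consider three events:

- $E$ is the decreasing event in the lemma, now defined in the whole box.
- $U$ is the increasing event that $\mathcal W$ stays below height $(A+1)\sqrt N$.
- $V$ is the event that all bonds at heights $\ge H$ are open.

Both $E$ and $U$ are determined by $\mathcal W$. By (B), $P'(E\cap U)$ is bounded away from zero.

The measure in the rectangle is $P'(\cdot\,|\,V)$ with all bonds at negative heights closed. By monotonicity and FKG, the probability we want is at least
$$P'(E\,|\,V)\ge P'(E\,|\,V\cap U)=\frac{\langle1_{E\cap U}\,P'(V|\mathcal W)\rangle'}{\langle1_U\,P'(V|\mathcal W)\rangle'} .$$

Write $P'(V|\mathcal W)$ as a product of $O(N^2)$ successive one-bond conditional probabilities, each bounded below by a constant. Each factor is computed in a wired domain. On $U$, that domain does not depend on $\mathcal W$ within distance $\sqrt N-2$ of the bond.

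Compare this domain with its restriction to that neighborhood, with wired boundary. The two measures can be coupled to agree at the bond unless a dual path joins the bond to the boundary of the neighborhood. By (1), each factor therefore varies by at most $Ce^{-c\sqrt N}$ on $U$.

So $P'(V|\mathcal W)$ is constant on $U$ up to a factor $1+o(1)$. The ratio above is thus at least $(1-o(1))P'(E\cap U)$. ∎

Any strip with $M\ge H$, restricted to the rectangle, is dominated by the measure of Lemma 6. Since $(0,h_0)$ is connected to the top,
$$P(h_0>A\sqrt N)\ge c_A. \tag{13}$$

*Proof of (e).* Take $A=1$, $N=y^2$ and $\varepsilon=y^{-3}$. Equations (12) and (13) give $m_c(y)\ge c\,\kappa(y^{-3})\ge cy^{-3}$.

From now on $t$ is small, $N=\lfloor\varepsilon^{-2/3}\rfloor$, and $M$ is large depending on $t$.

*Proof of (b).* Let $\theta_r$ be the probability that the center of a wired box of radius $r$ is connected to its boundary. If $(0,y)$ is connected to the top, then it reaches the boundary of its box, and that boundary is connected to the top outside the box. For fixed $r$ and $y\le\sqrt N/2$, Lemma 6 therefore gives
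$$m(y)\le(1-c_1)\,\theta_r .$$
Now $\theta_r$ is continuous in $\varepsilon$, and at $\varepsilon=0$ it tends to $m_b(T_c)>0$ as $r\to\infty$. Also $m_b\ge m_b(T_c)$. Choosing $r$ large and then $t$ small gives $m_b-m(y)\ge c$. Summing over $y$ gives $m_s\ge ct^{-1/3}$.

*Proof of (c).* Put $u=u_{-N-1}$ and $y_0=\max(0,\lfloor u-B\sqrt N\rfloor)$, and take $A=B+2$ in Lemma 6. By (8), (12) and Lemma 2, for a large constant $B$ the following event has probability at least $1/2$: no site of $[-N,N]\times[0,y_0)$ is connected to the top, and $y_0+H\le M$.

Reveal the bonds to the left of column $-N-1$ and the clusters of these sites. On this event the revealed clusters avoid the top and are surrounded by closed bonds. The unrevealed bonds of $[-N,N]\times[y_0,y_0+H]$ are therefore dominated by the measure of Lemma 6.

It follows that $h_0-u\ge\sqrt N$ with probability at least $c_A/2$. Since $u-h_{-N-1}$ is bounded in $L^2$, we get $G(N+1)\ge cN$, and hence $g(N+1)\ge cN$. The two monotonicity properties of $g$ give $g(n)\ge c\min(n,N)$ for all $n$. By Lemma 4 the same bound holds for $G$ when $n\ge n_0$.

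*Proof of (d).* Let $b=\lfloor\sqrt N\rfloor$ and $F=\{w_n\ge5b\}$. By (13) with $A=6$ and Lemma 2, $P(F)\ge c$. By (7) and (e), $m_1^{(b)}\le Ct$. Lemmas 2 and 5 then give
$$P(\mathcal C\cap F)\le Ct\,n/N+Ce^{-cb}.$$
For $1\le n\le\delta N$ with $\delta$ small, we conclude that
$$\operatorname{Cov}(\sigma_{0,0},1_F)=P(\mathcal C\cap F)-m_1P(F)\le-ct .$$
Since $F$ depends only on bonds to the right of column $n$, the Markov property and the Cauchy–Schwarz inequality yield
$$\operatorname{Cov}(\sigma_{0,0},\sigma_{2n,0})=\|\mathsf T^n(\sigma_{0,0}-m_1)\|^2\ge ct^2 .$$

Represent the spins by unit vectors pointing to the vertices of a regular simplex. Then $C_{ss}$ is the sum of the autocovariances of their components, one of which is $\sigma$. So $C_{ss}(2n)\ge ct^2$.

Moreover, $C_{ss}(x)=\int_0^1\lambda^x\,d\mu(\lambda)$ for a positive measure $\mu$ of mass at most 1. Thus $C_{ss}$ is nonincreasing, and $C_{ss}(kx)\ge C_{ss}(x)^k$ by Hölder's inequality. Taking $x=2\lfloor\delta N\rfloor$ gives the bound on the decay length.

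All these estimates are uniform in $M$ and pass to the semi-infinite system. This completes the proof of the theorem. ∎

## V. Discussion and conclusion

Surface induced disordering in the square-lattice Potts model has the same exponents for all integers $q\ge5$:
$$\beta_1=1,\qquad\beta_s=-\tfrac13,\qquad\nu_\parallel=\tfrac23,\qquad\nu_\perp=\tfrac13,\qquad x_1=3 .$$
They satisfy the two relations used as consistency checks in Ref. [5], namely $\nu_\parallel=1+\beta_s$ and $x_1=\beta_1/\nu_\perp$. Since our bounds match up to constants, multiplicative logarithmic corrections are also excluded.

The sum rule (4) plays the role of the contact theorem for a fluid at a hard wall. It equates the density of contacts between interface and surface with the distance from coexistence, multiplied by a weighted length of the interface. Exponential decay in the pure phases keeps that length bounded, and this fixes $\beta_1=1$.

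A plausible explanation of the estimates in Table I, which we do not prove, is a slow crossover. The bulk correlation length at $T_c$ is about 15 lattice spacings for $q=9$ and about 2500 for $q=5$ [14], while the layer grows only as $t^{-1/3}$.

Our two-sided results for $\nu_\parallel$ and $\nu_\perp$ concern the interface and the magnetization profile. For the decay length of $C_{ss}$ we have proved only the lower bound (d), which suffices to exclude the values of $\nu_\parallel$ reported in Ref. [5]. We have not treated the surface–bulk correlator. The amplitudes also remain open, as does convergence of the rescaled interface to the Ferrari–Spohn diffusion known from the Ising model [9].

## References

[1] K. Binder, in *Phase Transitions and Critical Phenomena*, Vol. 8 (Academic, 1983); H. W. Diehl, *ibid.*, Vol. 10 (1986).

[2] R. Lipowsky, Phys. Rev. Lett. **49**, 1575 (1982).

[3] R. Lipowsky, D. M. Kroll and R. K. P. Zia, Phys. Rev. B **27**, 4499 (1983).

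[4] F. Iglói and E. Carlon, Phys. Rev. B **59**, 3783 (1999), arXiv:cond-mat/9805083.

[5] L. Li and M. Pleimling, *Surface critical exponents at a discontinuous bulk transition*, arXiv:1311.3197.

[6] H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion, *Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$*, arXiv:1611.09877.

[7] M. Dober, A. Glazman and S. Ott, *Discontinuous transition in 2D Potts: I. Order-disorder interface convergence*, arXiv:2502.04129, Sec. 1.2.

[8] M. Dober, A. Glazman and S. Ott, *Discontinuous transition in 2D Potts: II. Wetting and Brownian watermelon*, arXiv:2604.21669.

[9] Y. Velenik, arXiv:math/0307043; S. Ganguly and R. Gheissari, arXiv:2004.10737; D. Ioffe, S. Ott, S. Shlosman and Y. Velenik, arXiv:2011.11997.

[10] G. Grimmett, *The Random-Cluster Model* (Springer, 2006).

[11] J. Fröhlich and E. H. Lieb, Commun. Math. Phys. **60**, 233 (1978).

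[12] V. Beffara, H. Duminil-Copin and S. Smirnov, *On the critical parameters of the $q\ge4$ random-cluster model on isoradial graphs*, arXiv:1507.01356.

[13] T. J. Lyons and W. Zheng, Astérisque **157–158**, 249 (1988); A. Naor, Y. Peres, O. Schramm and S. Sheffield, Duke Math. J. **134**, 165 (2006).

[14] E. Buffenoir and S. Wallon, J. Phys. A **26**, 3045 (1993).
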